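# Local existence of the Borel transform in four-dimensional non-abelian gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $l$-loop coefficients of all correlation functions of gauge-invariant local operators in four-dimensional Euclidean Yang–Mills theory grow at most like $K^l\,l!$. Both cutoffs are removed and the quantum master equation holds exactly. The constant $K$ does not depend on the operators, on their number, or on the test functions. All the Borel transforms therefore converge in one common disc. The result holds for every massless renormalizable theory with semisimple gauge group and vanishing triangle anomaly, including massless QCD and chiral theories. For pure $SU(N)$ theory the disc is uniform in $N$ at fixed 't Hooft coupling, and the Borel transforms converge as $N\to\infty$.

## 1. Introduction

### 1.1 Previous results

Fröb, Holland and Hollands [1] proved that correlation functions of gauge-invariant operators in Yang–Mills theory exist and satisfy Ward identities at each fixed order of perturbation theory. Related results concern vertex functions [2], the operator product expansion [3] and the effective action [4]. None of these works controls the dependence of its bounds on the order.

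The basic question about the series as a whole is whether its coefficients grow at most like $K^l l!$, that is, whether its Borel transform converges near the origin. The discussion of renormalon and instanton singularities in QCD presupposes this.

De Calan and Rivasseau [5] proved such a bound for massive $\varphi^4_4$. It was extended to massless $\varphi^4_4$ [6] and sharpened to the expected radius in the massive case [7]. Feldman, Hurd, Rosen and Wright [8] proved it for QED. Keller [9] and Kopper [10] gave flow-equation proofs for massive $\varphi^4_4$.

To my knowledge, no such bound has been proved for a non-abelian gauge theory in four dimensions. There the cutoff breaks gauge invariance, and the counterterms that restore it are themselves sums of graphs which feed back into all higher orders.

### 1.2 Results

Let $G$ be a compact connected semisimple group, with an invariant inner product on its Lie algebra $\mathfrak g$. We allow real scalars $\varphi$ in an orthogonal representation, and left-handed Weyl fermions $\psi$ in a unitary representation with generators $T_a$. Either may be absent. With $D=\partial+A$, the Lagrangian is
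$$\mathcal L=\tfrac14|F|^2+\tfrac12|D\varphi|^2+\bar\psi\,\sigma\!\cdot\! D\psi+(\text{invariant Yukawa and quartic terms}).$$
The weight is $\exp(-\hbar^{-1}\int\mathcal L)$, so $\hbar=g^2$. We assume that the triangle anomaly vanishes:
$$\operatorname{Tr}\,T_a\{T_b,T_c\}=0. \tag{1}$$

An *observable* is a Grassmann-even gauge-invariant local polynomial, homogeneous of positive dimension. For observables $O_1,\dots,O_r$ of dimensions $d_i$, put $d=\sum d_i$ and
$$\|J\|_M=\sup_q\,(1+|q|/M)^{d+1}|\hat J(q)|.$$
Let $\mu$ be the renormalization scale.

**Theorem 1.** *There are a renormalization by local counterterms and a constant $K$ such that the following holds for all $r$ and all observables $O_1,\dots,O_r$.*

*(a) The effective action, with sources for the $O_i$, satisfies the quantum master equation at every scale and to all orders. BRST-exact insertions decouple from the correlation functions.*

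*(b) At each order the ultraviolet and infrared cutoffs can be removed. The limits*
$$\langle O_1(J_1)\cdots O_r(J_r)\rangle_c=(-\hbar)^{r-1}\sum_{l\ge0}\hbar^l\,\mathcal G_l(J_1,\dots,J_r)$$
*are Euclidean-covariant tempered distributions. For all $l\geq0$ and $M>0$,*
$$|\mathcal G_l(J_1,\dots,J_r)|\le C\,K^l\Big(l+\Big|\log\frac M\mu\Big|\Big)^l\,M^d\prod_i\|J_i\|_M. \tag{2}$$
*The constant $C$ depends on the observables, but not on $l$, $M$ or the $J_i$.*

*(c) Every Borel transform $\mathfrak B(z)=\sum_l\mathcal G_l\,z^l/l!$ converges, as a tempered distribution, for $|z|<1/(eK)$.*

For the second theorem let $\operatorname{tr}=N^{-1}\operatorname{Tr}$, and use the inner product $-N^2\operatorname{tr}XY$ on $\mathfrak{su}(N)$. Then $\hbar$ is the 't Hooft coupling, up to a factor 2.

**Theorem 2.** *In pure $SU(N)$ theory, let each $O_i$ be $N^2$ times a fixed polynomial in normalized traces of products of covariant derivatives of $F$. Then (2) holds with $K$ and $C/N^2$ independent of $N\ge2$. As $N\to\infty$, $N^{-2}\mathfrak B(z)$ converges locally uniformly in $|z|<1/(eK)$.*

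These are theorems about the perturbation series. They do not assert Borel summability or non-perturbative existence, and $K$ is not optimized. Abelian gauge factors and masses are not treated.

### 1.3 Method

We use Polchinski's equation with his compactly supported cutoff [11], and the scale-dependent master equation in the spirit of Becchi [12] and Costello [4]. As in [1], relevant terms are fixed at zero infrared cutoff and the symmetry is restored cohomologically. Inductive factorial bounds for flow equations go back to [9,10].

The main new point is that one weight, (15) below, is reproduced both by the flow and by the cohomological recursion for the counterterms. For insertions, the constants that depend on the observables either come with a factor $1/l$ or act during a bounded interval of scales. This is why $K$ is universal.

The only non-elementary result used without proof is the classical BRST cohomology quoted in §2.1.

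## 2. The algebraic setting

### 2.1 The classical theory

Let $\Phi=(A,c,\varphi,\psi,\bar\psi)$, where $c$ is the ghost. Each field has an antifield $\Phi^*$ of opposite parity and ghost number $-1-\operatorname{gh}\Phi$. As in [1], we assign the dimensions
$$[A]=[c]=[\varphi]=1,\qquad[\psi]=[\bar\psi]=\tfrac32,\qquad[\Phi^*]=3-[\Phi].$$
All are at least 1. The source $J_i$ has dimension $4-d_i$.

Write $\delta_\Phi$ for left derivatives. For an even Fourier multiplier $f$ and a Grassmann-even functional $F$, put
$$\Delta_f=\sum_\Phi\langle\delta_\Phi,f\delta_{\Phi^*}\rangle,\qquad (F,H)_f=\sum_\Phi\big(\langle\delta_{\Phi^*}F,f\delta_\Phi H\rangle+\langle\delta_\Phi F,f\delta_{\Phi^*}H\rangle\big).$$
The classical antibracket $(F,H)$ is the case $f=1$.

Let $sA=Dc$ and $sc=-\frac12[c,c]$, and let $s\Phi=-c\cdot\Phi$ for matter fields. The action
$$S=\int\mathcal L+\sum_\Phi\int\Phi^*s\Phi$$
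satisfies $(S,S)=0$. The differential $s=(S,\cdot)$ raises dimension and ghost number by one.

For $I\subset\{1,\dots,r\}$, let $\mathcal M_I^\gamma$ be the space of $G$-invariant, translation-invariant local functionals that are linear in each $J_i$ with $i\in I$, have ghost number $\gamma$, and have densities of dimension $4+\gamma$. It is finite-dimensional.

We use the following results of Barnich, Brandt and Henneaux [13] for semisimple $\mathfrak g$. They are algebraic, and pass to Euclidean signature by complexification.

* **(H1)** Every $s$-closed local polynomial of ghost number 1 is $s$-exact.
* **(H2)** Every $s$-closed $\mathrm{Spin}(4)$-invariant element of $\mathcal M^0_\emptyset$ equals $\int(O+sy)$ with $O$ gauge invariant. In particular, it is the integral of an $s$-closed density.
* **(H3)** Every $s$-closed $\mathrm{Spin}(4)$-invariant element of $\mathcal M^1_\emptyset$ equals $\mathcal A_\kappa+sy$. Here $\kappa$ is an invariant symmetric cubic form, and $\mathcal A_\kappa=\int\kappa_{abc}\,c^a\,dA^b\wedge dA^c+O(cA^3)$ is the chiral anomaly. It is linear in $\kappa$ and contains no antifields.

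Primitives can be chosen homogeneous and, by averaging, invariant under the compact symmetries of the cocycle.

If $I\ne\emptyset$, integration by parts writes each element of $\mathcal M_I^1$ uniquely with no derivatives on one chosen source. Applying (H1) to the coefficient of each monomial in the sources gives
$$\ker s\cap\mathcal M^1_I=s\mathcal M^0_I\qquad(I\neq\emptyset). \tag{3}$$

### 2.2 The flow equation and the master equation

Write $S=S_2+S_{\rm int}$ with $S_2$ quadratic, and let $Q=(S_2,\cdot)$. In the gauge sector,
$$QA=\partial c,\qquad Qc=0,\qquad QA^*_\mu=-\partial^2A_\mu+\partial_\mu\partial\!\cdot\!A,\qquad Qc^*=\partial\!\cdot\!A^*.$$
For $f$ vanishing near $p=0$, let $u_f=f/p^2$ and
$$P_f=\tfrac12\langle\delta_A,u_f\delta_A\rangle+\langle\delta_{A^*_\mu},\partial_\mu u_f\delta_c\rangle+\tfrac12\langle\delta_\varphi,u_f\delta_\varphi\rangle-\langle\delta_\psi,f(\sigma\!\cdot\!\partial)^{-1}\delta_{\bar\psi}\rangle.$$
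These are the Faddeev–Popov propagators in Feynman gauge, with $A^*_\mu$ in the role of $\partial_\mu\bar c$. They satisfy
$$[P_f,Q]=\Delta_f. \tag{4}$$
Indeed, the first term of $P_f$ gives $\langle\delta_A,f\delta_{A^*}\rangle+\langle\delta_{A_\mu},u_f\partial_\mu\partial_\nu\delta_{A^*_\nu}\rangle$. The second gives $\langle\delta_c,f\delta_{c^*}\rangle$ minus the same longitudinal term. The last two give the matter part of $\Delta_f$.

From (4) and $Q^2=0$ we get $Q\Delta_f+\Delta_fQ=0$. This holds for every $f$, because the symbol of the anticommutator is $f$ times a polynomial.

Set $\mu=1$. Fix a smooth radial function $\chi$ equal to 1 for $|p|\le\frac12$ and to 0 for $|p|\ge1$. Put
$$\chi_t(p)=\chi(e^{-t}p),\qquad P_t=P_{\partial_t\chi_t},\qquad\Delta_t=\Delta_{\chi_t},\qquad(\cdot,\cdot)_t=(\cdot,\cdot)_{\chi_t}.$$
Define $\Gamma_t(F,H)=P_t(FH)-(P_tF)H-FP_tH$. The flow equation is
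$$\partial_tV=-\hbar P_tV+\tfrac12\Gamma_t(V,V). \tag{5}$$
The quantum master equation is $\Sigma=0$, where
$$\Sigma=QV+\tfrac12(V,V)_t-\hbar\Delta_tV.$$

We keep only terms at most linear in each source and write $V=\sum\hbar^lV_{I,l,n}$. A term with source set $I$ and $n$ legs has the form
$$\sum_a\int F^a(\mathbf p)\,(2\pi)^4\delta\Big(\sum p_j+\sum q_i\Big)\prod_{j=1}^n\hat\Phi_{a_j}(p_j)\prod_{i\in I}\hat J_i(q_i).$$
Here $\mathbf p=(p,q)$, and the labels $a_j$ run over components of fields and antifields. The kernel $F$ is smooth, graded symmetric and $G$-invariant. Constants ($I=\emptyset$, $n=0$) are dropped. We always require $V_{\emptyset,0,n}=0$ for $n\le2$.

Let $\mathcal D=Q+(V,\cdot)_t-\hbar\Delta_t$. By (4), the operator $Q-\hbar\Delta_t$ has square zero and commutes with $\partial_t+\hbar P_t$. Applying these two facts to $e^{-V/\hbar}$ gives, for any even $V$,
$$\mathcal D\Sigma=0, \tag{6}$$
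$$\partial_t\Sigma+\hbar P_t\Sigma-\Gamma_t(V,\Sigma)=\mathcal D\big(\partial_tV+\hbar P_tV-\tfrac12\Gamma_t(V,V)\big). \tag{7}$$
At each order these are finite identities between connected contractions. They can be derived with the momentum $\delta$-functions mollified, and they survive the limit because all contracted momenta are bounded.

## 3. The renormalized flow

Each kernel is assigned an integer *degree* $\nu$. The degree of $V_I$ is $\nu_I=4+\sum_{i\in I}(d_i-4)$. The operator $P_t$ preserves degree, and $Q$ and $\Delta_t$ raise it by one. The brackets $\Gamma_t$ and $(\cdot,\cdot)_t$ have degrees $\nu_1+\nu_2-4$ and $\nu_1+\nu_2-3$ respectively.

Let $[a]\geq n$ be the total dimension of the legs. Let $|\mathbf p|_1$ be the sum of the lengths of all momenta, and let $\Omega_t$ be the set where each momentum has length at most $e^t$. Define
$$|F|_{j,t}=\max_a\,e^{([a]+j-\nu)t}\sup\big|\partial_{\mathbf e_1}\cdots\partial_{\mathbf e_j}F^a(\mathbf p)\big|,\qquad\|F\|_t=\sum_{j\le k}\frac{\rho^j}{j!}|F|_{j,t}.$$
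The supremum is over $\mathbf p\in\Omega_t$ and momentum-conserving directions with $|\mathbf e_i|_1\le1$. We always take $k\ge|\nu|+1$.

A family $F(t)$ is *tempered* if each $|F(t)|_{j,t}$ is bounded by a polynomial in $|t|$.

**Lemma 3.** *There are a constant $C_0$, independent of $k$ and of the sources, and numbers $\rho_k>0$, such that for $\rho\le\rho_k$*
$$\|P_tF_{n+2}\|_t\le C_0(n+2)^2\|F_{n+2}\|_t,\qquad\|\Gamma_t(F_{n_1},H_{n_2})\|_t\le C_0n_1n_2\|F_{n_1}\|_t\|H_{n_2}\|_t.$$
*The same bounds hold for $\Delta_t$ and $(\cdot,\cdot)_t$.*

*Proof.* The propagator joining legs $b,b'$ is $e^{([b]+[b']-4)t}$ times a fixed smooth function of $e^{-t}p$ supported in the unit ball. For $\Delta_t$ the exponent is $[b]+[b']-3=0$. So the powers of $e^t$ match, and all arguments stay in $\Omega_t$.

In the linear term no derivative falls on the propagator. In the bilinear term, let $U$ index the external momenta of one factor. A direction $\mathbf e$ induces on that factor the direction $(\mathbf e_U,\sum_{j\notin U}e_j)$, whose norm is at most $|\mathbf e|_1$. The same bound holds for the momentum of the joining line.

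By Leibniz's rule, the norm of the product is at most the product of the three norms. For small $\rho$, the norm of the propagator is at most twice its $j=0$ part. ∎

The same computation shows that the argument of each factor, and the momentum of the line, have norm at most $|\mathbf p|_1$. Hence
$$\Gamma_t(F,H)=0\quad\text{and}\quad(F,H)_t=(F,H)\qquad\text{for }|\mathbf p|_1<e^t/2. \tag{8}$$
Also $\Gamma_t(F,\cdot)=0$ if $F$ has one leg and no sources, since the line then has momentum zero.

Let $\pi_<F^a$ and $\pi_0F^a$ be the sums of the Taylor terms at $\mathbf p=0$ whose orders $j$ satisfy $[a]+j<\nu$ and $[a]+j=\nu$ respectively. Put $\pi_>=1-\pi_<-\pi_0$.

**Lemma 4.** *With $C=C(\nu,|I|,k,\rho)$,*
$$\|\pi_0F\|_t\le C\|F\|_\tau\quad\text{for all }\tau,$$
$$\|\pi_<F\|_t\le Ce^{-(t-\tau)/2}\|F\|_\tau\quad(\tau\le t),\qquad\|\pi_>F\|_t\le Ce^{-(\tau-t)/2}\|F\|_\tau\quad(\tau\ge t).$$
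*If $n>\nu$, then $\pi_>F=F$ and $\|F\|_t\le e^{-(n-\nu)(\tau-t)}\|F\|_\tau$ for $\tau\geq t$.*

*Proof.* The last claim follows from $\Omega_t\subset\Omega_\tau$ and $[a]\ge n$. So assume $n\le\nu$.

A Taylor coefficient of order $j$ is at most $Ce^{(\nu-[a]-j)\tau}\|F\|_\tau$. Since dimensions lie in $\frac12\mathbb Z$, this gives the first two bounds.

Let $j_0\le k$ be the least nonnegative integer with $[a]+j_0>\nu$. The derivatives of $\pi_>F^a$ of order at least $j_0$ are those of $F^a$, and rescaling gains at least $e^{-(\tau-t)/2}$. Lower derivatives vanish at 0, so Taylor's formula on the convex set $\Omega_t$ bounds them by those of order $j_0$. ∎

For an ultraviolet cutoff $T\in[0,\infty]$ and $t\le T$, define
$$(\operatorname{Int}R)(t)=\int_{-\infty}^t\pi_<R\,d\tau+\int_0^t\pi_0R\,d\tau-\int_t^T\pi_>R\,d\tau.$$
Given *marginal data* $v_{I,l}\in\mathcal M^0_I$, we solve
$$V=v+\operatorname{Int}\big(-\hbar PV+\tfrac12\Gamma(V,V)\big). \tag{9}$$
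Order the kernels by $|I|$, then by $l$, then by $n$. The right side of (9) contains only earlier kernels, so (9) is a recursion. It has the following properties.

* By Lemmas 3 and 4, it defines a tempered solution of (5) with $\pi_0V(0)=v$. The kernels are smooth at all momenta, since each $\mathbf p$ lies in $\Omega_\tau$ for large $\tau$.
* The bounds are uniform in $T$. By induction and dominated convergence, the kernels converge as $T\to\infty$ to those for $T=\infty$, locally uniformly with all momentum derivatives.
* For finite $T$ we have $\pi_>V(T)=0$. Thus $V(T)$ is a local bare interaction of dimension at most 4. Then $V(t)$ is the sum of its connected graphs, with propagators cut off by $\chi_T-\chi_t$.
* By (8), $V_{I,0}(t)=v_{I,0}$ near $\mathbf p=0$.

Letting $\tau\to\pm\infty$ in Lemma 4 gives a uniqueness principle:
$$\text{a tempered kernel that is independent of }t\in\mathbb R\text{ and has }\pi_0F=0\text{ vanishes.} \tag{10}$$
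By induction, tempered solutions on $\mathbb R$ of (5), or of its linearization, are determined order by order by their marginal data.

At tree level we take $v_{\emptyset,0}=S_{\rm int}$, $v_{\{i\},0}=\int J_iO_i$, and $v_{I,0}=0$ for $|I|\ge2$. Since $S$ is homogeneous, (8) gives
$$\pi_0\big(QF+(V_{\emptyset,0},F)_t\big)=s\,\pi_0F. \tag{11}$$

## 4. Solving the master equation

In this section $T=\infty$. By (11), for $(I,l)\ne(\emptyset,0)$,
$$\pi_0\Sigma_{I,l}(0)=s\,v_{I,l}+b_{I,l},$$
where
$$b_{I,l}=\pi_0\Big[\tfrac12{\sum}'(V_{I_1,l_1},V_{I_2,l_2})_t-\Delta_tV_{I,l-1}\Big]_{t=0}. \tag{12}$$
The sum runs over $I_1\sqcup I_2=I$ and $l_1+l_2=l$, omitting terms with a factor $V_{\emptyset,0}$. So $b_{I,l}$ does not involve $V_{I,l}$.

**Lemma 5.** *We have $\Sigma_{\emptyset,0}=0$. Suppose that $\Sigma_{I',l'}=0$ whenever $I'\subset I$, $l'\le l$ and $(I',l')\ne(I,l)$. Then $s\,b_{I,l}=0$. If in addition $s\,v_{I,l}=-b_{I,l}$, then $\Sigma_{I,l}=0$.*

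*Proof.* Under the hypothesis, (6) and (7) reduce to
$$Q\Sigma_{I,l}+(V_{\emptyset,0},\Sigma_{I,l})_t=0,\qquad\partial_t\Sigma_{I,l}=\Gamma_t(V_{\emptyset,0},\Sigma_{I,l}).$$
The first identity and (11) give $s\,b_{I,l}=0$.

In the second, the right side with $n$ legs contains only kernels of $\Sigma_{I,l}$ with fewer legs. All kernels of $\Sigma$ are tempered. So if $\pi_0\Sigma_{I,l}(0)=0$, then (10) and induction on $n$ give $\Sigma_{I,l}=0$. This also applies to $(\emptyset,0)$, where the marginal part is $\frac12(S,S)=0$. ∎

For $I\ne\emptyset$, (3) shows that $b_{I,l}$ is exact. For $I=\emptyset$ we need the Adler–Bardeen theorem [14]. It is known by other methods, and we prove it in the present setting. The idea of using a position-dependent coupling is taken from Kraus [15].

**Lemma 6.** *Let $L\geq1$. Suppose that, for $l<L$, the data $v_{\emptyset,l}$ are $\mathrm{Spin}(4)$-invariant and $\Sigma_{\emptyset,l}=0$. Then $b_{\emptyset,L}\in s\mathcal M^0_\emptyset$.*

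*Proof.* In this proof $V$, $\Sigma$ and $\mathcal D$ are source-free, and all data are chosen $\mathrm{Spin}(4)$-invariant. By Lemma 5 and (H3), we can choose $v_{\emptyset,L}$ so that $\pi_0\Sigma_L(0)=\mathcal A_\kappa=:\mathcal A$. Set the higher data to zero. We must show that $\mathcal A$ is exact.

*The case $L=1$.* For an invariant $b\in\mathcal M^1_\emptyset$, take the coefficient of $\int c^a\,dA^b\wedge dA^c$ and symmetrize its three colour indices. Call the result $\omega(b)$. Then $\omega(\mathcal A_\kappa)=\kappa$.

In an invariant $y\in\mathcal M^0_\emptyset$, the only term that can contribute to $\omega(sy)$ is $\int y_{abc}A^a\wedge A^b\wedge dA^c$. Since $y_{abc}$ is antisymmetric in $a,b$, we get $\omega(sy)=0$. Hence $\kappa=\omega(b_{\emptyset,1})$.

By (12), $b_{\emptyset,1}$ is a sum of one-loop graphs. With external legs $c,A,A$, the tensor $\epsilon^{\mu\nu\rho\sigma}$ arises only from a spinor loop. The colour factor of such a graph is either a trace of three generators, or contains a structure constant with two external indices. Its symmetrization vanishes, by (1) or by antisymmetry. So $\kappa=0$.

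*The case $L\ge2$.* Let $\mathcal E$ multiply a term with $n$ legs and $l$ loops by $n+2l-2$. This grading is preserved by $Q$, $\hbar P_t$ and $\hbar\Delta_t$, and is additive under both brackets. Therefore $\mathcal EV$ solves the linearized flow equation, and
$$\mathcal D(\mathcal EV)=\mathcal E\Sigma. \tag{13}$$

Introduce a source $J$ of dimension 0, and the operator
$$\mathcal N_J=\sum_\Phi\int J\,(\Phi\,\delta_\Phi-\Phi^*\delta_{\Phi^*}).$$
It is a derivation of the classical antibracket. Hence $w_0(J)=\mathcal N_JS-2\int J\mathcal L$ is $s$-closed. Setting $J=1$ means restricting kernels to zero source momentum. Since $S-\int\mathcal L$ is linear in the antifields, $w_0(1)=\mathcal ES_{\rm int}$.

We construct a tempered solution $W(J)$ of the linearized flow equation, with tree-level data $w_0$, such that
$$\mathcal DW=O(\hbar^L),\qquad W(1)=\mathcal EV+O(\hbar^L).$$
Note that $\mathcal DW$ is the $J$-linear part of the master equation for $V+W$, so Lemma 5 applies to it below order $L$.

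At order zero both requirements hold, by Lemma 5 and uniqueness. At order $0<l<L$, Lemma 5 and (3) provide data $w_l$ with $(\mathcal DW)_l=0$. By (13) and (11), $\pi_0(\mathcal EV-W(1))_l(0)$ is then $s$-closed. By (H2) it equals $\int o$ with $so=0$. Adding $\int Jo$ to $w_l$ meets both requirements at order $l$.

Now put $\xi(J)=\pi_0(\mathcal DW)_L(0)$. The $J$-linear part of (6) for $V+W$ gives, at order $L$,
$$s\xi+(w_0,\mathcal A)=0.$$
Since $\mathcal L$ and $\mathcal A$ contain no antifields, $(w_0,\mathcal A)=(\mathcal N_JS,\mathcal A)$. Applying $\mathcal N_J$ to $(S,\mathcal A)=0$ shows that this equals $-s\mathcal N_J\mathcal A$. By (3), $\xi-\mathcal N_J\mathcal A$ is exact. Thus, modulo $s\mathcal M^0_\emptyset$,
$$\xi(1)\equiv\mathcal N_1\mathcal A.$$
On the other hand, (13) and (11) give
$$\xi(1)\equiv\pi_0(\mathcal E\Sigma)_L(0)=\mathcal N_1\mathcal A+(2L-2)\mathcal A.$$
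Since $L\ne1$, $\mathcal A$ is exact. ∎

**Definition of the scheme.** Fix linear maps $h_I:\mathcal M^1_I\to\mathcal M^0_I$ with $sh_Ib=b$ for exact $b$. We take the Moore–Penrose inverses of $s$ for inner products invariant under $\mathrm{Spin}(4)$ and under relabelling of sources. For $l\ge1$ set
$$v_{I,l}=-h_I\,b_{I,l}. \tag{14}$$
By induction, Lemmas 5 and 6 and (3) give $\Sigma=0$. The maps $h_I$ do not depend on $l$, which is essential below. For finite $T$ we use the same data $v$.

## 5. Factorial bounds on the flow

### 5.1 The weight

For $\alpha,\beta\ge1$ put
$$m_{l,n}(t)=\frac{\alpha^{n-2}\,\beta^l\,(2n+4l+|t|)^l}{(n+1)^3(l+1)^2}. \tag{15}$$
For kernels of degree $\nu$, let $n_*=2|\nu|+2$.

**Lemma 7.** *The following hold with constants independent of $\alpha$ and $\beta$.*

*(a) $m_{l,n}(0)\le m_{l,n}(\tau)\le e^{|\tau-t|/4}m_{l,n}(t)$.*

*(b) For $l\geq1$,*
$$(n+2)^2m_{l-1,n+2}\le\frac{16\alpha^2}{\beta}\,\frac{(n+1)^2}{2n+4l+|t|}\,m_{l,n}\le\frac{8\alpha^2}\beta(n+1)\,m_{l,n}.$$

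*(c) Summing over $l_1+l_2=l$ and $n_1+n_2=n+2$ with $n_i\ge1$,*
$$\sum n_1n_2\,m_{l_1,n_1}m_{l_2,n_2}\le C(n+1)\,m_{l,n}.$$

*(d) For $n\le n_*$ and $t=0$, the terms in (c) with $l_1,l_2\ge1$ sum to at most $C(n_*)\,m_{l,n}(0)/l$.*

*(e) For $n,n'\le n_*$, we have $m_{l,n'}(0)\le C(n_*)\,\alpha^{n_*}m_{l,n}(0)$.*

*Proof.* The logarithmic derivative of $m_{l,n}$ in $|t|$ lies in $[0,\frac14]$, which gives (a). For (b), note that $2n+4l$ is unchanged under $(l,n)\to(l-1,n+2)$.

For (c), use $2n_i+4l_i\le2n+4l+2$. It gives
$$\frac{\prod_i(2n_i+4l_i+|t|)^{l_i}}{(2n+4l+|t|)^l}\le e^{1/2}.$$
Then apply $\sum_{i+j=u}(i+1)^{-2}(j+1)^{-2}\le C(u+1)^{-2}$ to both sums.

For (d), we may assume $l\ge2n_*+2$. Let $j=\min(l_1,l_2)\le l/2$. At $t=0$ the displayed ratio is at most
$$e^{1/2}\Big(\frac{2n_*+2+4j}{4l}\Big)^j\le e^{1/2}\,\frac{2n_*+2+4j}{4l}\Big(\frac34\Big)^{j-1}\le\frac{C(n_*)}l.$$
Finally, (e) follows from $(1+n_*/(2l))^l\le e^{n_*/2}$. ∎

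**Lemma 8.** *Let $R(t)$ have $n$ legs, and write $m=m_{l,n}(t)$. All bounds below are for all $t\le T$, and $C=C(\nu,|I|,k,\rho)$.*

*(i) If $n>n_*$ and $\|R\|_t\le x(n+1)m$, then $\|\operatorname{Int}R\|_t\le2xm$.*

*(ii) If $n\le n_*$, $\pi_0R=0$ and $\|R\|_t\le x(n+1)m$, then $\|\operatorname{Int}R\|_t\le Cxm$.*

*(iii) If $n\le n_*$, $l\ge1$ and $\|R\|_t\le xm/(2n+4l+|t|)$, then $\|\operatorname{Int}R\|_t\le Cxm/l$.*

*Proof.* Combine Lemma 4 with Lemma 7(a). For (i), use $n-\nu-\frac14\ge\frac12(n+1)$. For the $\pi_<$ and $\pi_>$ parts of (ii) and (iii), an integrable factor $e^{-|\tau-t|/4}$ remains. For the $\pi_0$ part of (iii), use
$$\int_0^{|t|}(2n+4l+u)^{l-1}du\le(2n+4l+|t|)^l/l.\qquad∎$$

By (8), the hypothesis $\pi_0R=0$ holds for every term of the form $\Gamma_t(F,H)$.

### 5.2 The action and its counterterms

**Proposition 9.** *For every sufficiently small $\varepsilon>0$ there are $\alpha,\beta$ with $\alpha^2/\beta\le\varepsilon$, and constants $C_j$, such that for all $l,n$ and $t\le T$*
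$$|V_{\emptyset,l,n}(t)|_{0,t}\le\varepsilon\,m_{l,n}(t),\qquad|V_{\emptyset,l,n}(t)|_{j,t}\le C_j\,m_{l,n}(t)\quad(j\ge1).$$

*Proof.* Here $\nu=4$ and $n_*=10$. First take $T=\infty$, $k=5$ and $\rho=\rho_5$. Let
$$X_{l,n}=\sup_t\|V_{\emptyset,l,n}(t)\|_t/m_{l,n}(t).$$
We show inductively that $X_{0,n}\le\varepsilon$, and that $X_{l,n}\le\delta$ for $l\ge1$, for a suitable $\delta\le\varepsilon\le1$. Below, $C$ is independent of $\alpha,\beta,\varepsilon,\delta,l,n$.

Since $S_{\rm int}$ is cubic and quartic, Lemmas 3, 7 and 8 give
$$X_{0,n}\le C/\alpha+C\varepsilon^2.$$

Let $l\ge1$. Both factors of every bracket in (12) have positive loop order. So Lemmas 3, 4 and 7(b,c) bound the $n'$-leg part of $b_{\emptyset,l}$ by $C(\delta^2+\alpha^2/\beta)\,m_{l,n'}(0)$. The map $h_\emptyset$ is fixed, and the norm of a marginal term does not depend on $t$. Lemma 7(a,e) therefore gives
$$\|v_{\emptyset,l,n}\|_t\le C\alpha^{10}(\delta^2+\alpha^2/\beta)\,m_{l,n}(t). \tag{16}$$
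In every term of $\Gamma(V,V)_l$, at least one factor has positive loop order. Hence (9) and Lemma 8 give
$$X_{l,n}\le C\varepsilon\delta+C\alpha^{10}\delta^2+C\alpha^{12}/\beta.$$

Choose the constants in this order:

1. $\varepsilon$ with $C\varepsilon\le\frac14$;
2. $\alpha$ with $C/\alpha\le\varepsilon/2$;
3. $\delta\le\varepsilon$ with $C\alpha^{10}\delta\le\frac14$;
4. $\beta$ with $C\alpha^{12}/\beta\le\delta/2$ and $\alpha^2/\beta\le\varepsilon$.

The induction closes. For finite $T$ the data already satisfy (16), so the same induction applies.

It remains to treat $j\ge6$, which we do by induction on $j$. Such derivatives annihilate the relevant and marginal terms. With $R$ the right side of (5),
$$|V_{\emptyset,l,n}(t)|_{j,t}\le\int_t^Te^{-(n+2)(\tau-t)}|R_{l,n}(\tau)|_{j,\tau}\,d\tau.$$
Suppose the $j$-th derivatives of all earlier kernels are bounded by $x$ times their weights. In Leibniz's rule, separate the terms in which all $j$ derivatives fall on one kernel. This gives
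$$|R_{l,n}|_{j,\tau}\le(C\varepsilon x+C'_j)(n+1)\,m_{l,n}(\tau),$$
with $C$ independent of $j$. The integral is at most $(C\varepsilon x+C'_j)\,m_{l,n}(t)$. If $C\varepsilon\le\frac12$, the bound $x=2C'_j$ is reproduced. ∎

Define the linearized flow operator
$$\mathsf L_tW=-\hbar P_tW+\Gamma_t(V_\emptyset,W).$$
For any $k$, Proposition 9 lets us take $\rho\le\rho_k$ so small that $\|V_{\emptyset,l,n}\|_t\le2\varepsilon m_{l,n}$. Suppose $\|W_{l',n'}\|_t\le x\,m_{l',n'}$ for all $(l',n')$ earlier than $(l,n)$. Lemmas 3 and 7 then bound $(\mathsf L_tW)_{l,n}$ by $C\varepsilon x(n+1)m_{l,n}$, where $C$ depends only on $C_0$. We fix $\varepsilon$ so small that this reads
$$\|(\mathsf L_tW)_{l,n}\|_t\le\tfrac1{16}\,x\,(n+1)\,m_{l,n}(t). \tag{17}$$
**From now on $\varepsilon,\alpha,\beta$ are fixed.** They do not depend on the observables.

### 5.3 Insertions obey the same weight

**Proposition 10.** *For every $I\ne\emptyset$ and every $k$, there is $C$ such that $\|V_{I,l,n}(t)\|_t\le C\,m_{l,n}(t)$ for all $l,n,T$ and $t\le T$.*

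*Proof.* We use induction on $|I|$, and first take $T=\infty$. Constants may now depend on $I$, $k$ and the observables, but not on $l,n,t$. Put
$$X_{l,n}=\sup_t\frac{\|V_{I,l,n}(t)\|_t}{m_{l,n}(t)},\qquad Y_l=\sup_{l'\le l,\ n}X_{l',n}.$$
We have $\partial_tV_I=\mathsf L_tV_I+R_I$, where $R_I$ collects the terms $\frac12\Gamma_t(V_{I_1},V_{I_2})$ with $I_1,I_2\neq\emptyset$. By the induction on $|I|$,
$$\|R_{I,l,n}\|_t\le C(n+1)\,m_{l,n}(t).$$

*Step 1: the inhomogeneous part.* For $n\le n_*$, use (8) to write (9) as
$$V_{I,l,n}(t)=U_{l,n}(t)-\int_t^T\Gamma_\tau(V_\emptyset,V_I)_{l,n}\,d\tau,\qquad U=v_I+\operatorname{Int}(-\hbar PV_I+R_I). \tag{18}$$
Let $\bar U_l$ be the supremum of $\|U_{l',n}(t)\|_t/m_{l',n}(t)$ over $l'\le l$, $n\le n_*$ and $t$. By Lemma 8(ii), $\bar U_0\le C$.

*Step 2: few legs.* We claim that $X_{l',n}\le C\bar U_l$ for $l'\le l$ and $n\le n_*$.

Fix $t_0$. Let $\theta=\log(2n_*+2|I|)$ and
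$$\Omega'=\{|\mathbf p|_1\le e^{t_0+\theta}/2\}\supset\Omega_{t_0}.$$
Let $\|\cdot\|'_t$ be the norm with suprema restricted to $\Omega_t\cap\Omega'$. Lemma 3 holds for $\Gamma_t$ in these norms, because the arguments of the factors have norm at most $|\mathbf p|_1$.

On $\Omega'$ the integrand in (18) vanishes for $\tau>t_0+\theta$. It involves only kernels of $V_I$ with at most $n$ legs, since one-leg kernels of $V_\emptyset$ do not contribute.

Let $t_1=\min(T,t_0+\theta)$. For $t_0\le t\le\tau\le t_1$ we have $\|F\|'_t\le C\|F\|'_\tau$ and $m_{l',n}(\tau)\le Cm_{l',n}(t)$. Hence
$$y(t)=\max_{l'\le l,\ n\le n_*}\frac{\|V_{I,l',n}(t)\|'_t}{m_{l',n}(t)}\quad\text{satisfies}\quad y(t)\le\bar U_l+C\int_t^{t_1}y(\tau)\,d\tau.$$
Gronwall's inequality gives $y(t_0)\le e^{C\theta}\bar U_l$. At $t_0$ the primed and unprimed norms agree, which proves the claim.

*Step 3: many legs.* Let $n>n_*$, and let $x$ bound all earlier $X$. Then (17) and Lemma 8(i) give $X_{l,n}\le x/8+C$. Together with Step 2, induction gives
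$$Y_l\le C(1+\bar U_l). \tag{19}$$
In particular $Y_0\le C$.

*Step 4: the counterterms.* Let $l\ge1$. Only kernels with $n\le\nu_I+1\le n_*$ occur in $b_{I,l}$. Relative to $m_{l,n}(0)$, the terms of (12) are bounded as follows.

| Term | Bound | Reason |
|---|---|---|
| both factors carry sources | $C$ | induction on $I$ |
| $(V_{\emptyset,l},V_{I,0})$ | $C$ | $Y_0\le C$ |
| $(V_{\emptyset,l_1},V_{I,l_2})$ with $l_1,l_2\ge1$ | $CY_{l-1}/l$ | Lemma 7(d) |
| $\Delta V_{I,l-1}$ | $CY_{l-1}/l$ | Lemma 7(b) |

By (14) and Lemma 7(a,e),
$$\|v_{I,l,n}\|_t\le C(1+Y_{l-1}/l)\,m_{l,n}(t).$$
The rest of $U_{l,n}$ obeys the same bound, by Lemma 7(b) and Lemma 8(ii,iii). So (19) gives
$$Y_l\le C\Big(1+\max_{1\le j\le l}Y_{j-1}/j\Big).$$
Thus every $Y_l$ is finite. With $j_0=\lceil2C\rceil$, monotonicity of $Y_l$ gives $Y_l\le C(1+Y_{j_0})+Y_l/2$. So $Y_l$ is bounded.

For finite $T$ the data are now known to be bounded by $Cm_{l,n}$, and the same argument applies. ∎

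## 6. The infrared limit and the proof of Theorem 1

First suppose that all $\hat J_i$ are smooth and supported in $|q|\le M=e^\sigma$, with $\sigma\le T$. Normalize them by $M^{d_i}\sup|\hat J_i|=1$.

Let $W_{I,l,n}(t;p)$ be the kernel of $V_{I,l,n}(t)$, including its $\delta$-function, integrated against the sources. For $I=\{1,\dots,r\}$, the number $W_{I,l,0}(t)$ is $\mathcal G_l$ with cutoffs $e^t$ and $e^T$. Define
$$[\![W]\!]_t=\max_a\,e^{[a]t}\sup_{|p_j|\le e^t}|W^a(p)|.$$
The source integrals have volume at most $CM^{4(|I|-1)}$, and $\nu_I+4(|I|-1)=\sum_{i\in I}d_i$. So Proposition 10 gives
$$[\![W_{I,l,n}(\sigma)]\!]_\sigma\le C\,m_{l,n}(\sigma). \tag{20}$$

The $W_I$ satisfy
$$\partial_tW_I=\mathsf L_tW_I+\tfrac12\sum_{I_1,I_2\ne\emptyset}\Gamma_t(W_{I_1},W_{I_2}).$$
The derivative-free bounds of Lemma 3, and hence (17), hold for $[\![\cdot]\!]_t$ with the same proof. In $\Gamma_t(W_{I_1},W_{I_2})$ the momentum of the line is now integrated. This supplies the factor $e^{4t}$ needed to match the powers.

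We claim that for $n\ge1$ and $t\le\sigma$,
$$[\![W_{I,l,n}(t)]\!]_t\le x_I\,e^{(t-\sigma)/2}\,m_{l,n}(t). \tag{21}$$
The right side of the flow equation contains only earlier kernels with at least one leg. Assuming (21) for those gives
$$[\![\partial_\tau W_{I,l,n}]\!]_\tau\le\big(\tfrac1{16}x_I+C\big)(n+1)\,e^{(\tau-\sigma)/2}\,m_{l,n}(\tau), \tag{22}$$
with $C$ independent of $x_I$.

For $\tau\ge t$ we have $[\![W]\!]_t\le e^{-n(\tau-t)}[\![W]\!]_\tau$. Integrate (22) down from $\sigma$, using (20) and Lemma 7(a). The result is (21) with constant
$$C+\frac{n+1}{n-3/4}\Big(\frac{x_I}{16}+C\Big)\le\frac{x_I}2+9C.$$
So $x_I=18C$ proves the claim.

For $n=0$, (22) now gives
$$|\partial_tW_{I,l,0}(t)|\le Ce^{(t-\sigma)/4}\,m_{l,0}(\sigma).$$
Thus $W_{I,l,0}(t)$ converges as $t\to-\infty$, uniformly in $T$. By §3 it converges as $T\to\infty$ for fixed $t$. The joint limit therefore exists, and without the normalization it satisfies
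$$|\mathcal G_l(J_1,\dots,J_r)|\le C\beta^l(4l+|\log M|)^l\,M^d\prod_i\sup|\hat J_i|. \tag{23}$$

**General test functions.** Fix any $M>0$. Split each $\hat J_i$ smoothly into a piece supported in $|q|\le M$ (index $j_i=0$) and pieces supported in $2^{j_i-2}M\le|q|\le2^{j_i}M$. The piece with index $j_i$ is bounded by $C2^{-(d+1)j_i}\|J_i\|_M$.

Apply (23) at the scale $2^jM$, where $j=\max j_i$. By Lemma 7(a), the change of scale costs at most $2^{(d+1/4)j}$. The sum over all $j_i$ converges, and gives (2) with $K=4\beta$.

By density and the kernel theorem, $\mathcal G_l$ is a tempered distribution. It is covariant because (9) and (14) are equivariant and multilinear in the observables. This proves (b). Part (c) follows from $(l+u)^l\le l!\,e^{l+u}$ for $u\ge0$.

**Decoupling.** The master equation was proved in §4. It remains to check the second statement of (a).

Let $X$ be an odd, homogeneous, $G$-invariant local polynomial of ghost number $-1$. Let $Z$ be the tempered solution of the flow equation linearized around the full $V$, with marginal data $\int J_0X$. Since $\Sigma=0$, the linearization of (7) shows that $\mathcal DZ$ solves the same equation. By uniqueness, $\mathcal DZ$ is a renormalized insertion of $sX+O(\hbar)$, together with its contact terms. This is what we mean by a BRST-exact insertion.

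Multiplying $X$ by an odd constant makes $Z$ one more insertion, with prescribed marginal data. So Proposition 10 and (21) apply to it. The field-independent part of $\mathcal DZ$ consists of $\Delta_t$ applied to two-leg kernels, and of brackets $(\cdot,\cdot)_t$ of one-leg kernels. Compared with $P_t$ and $\Gamma_t$, these operations carry an extra factor $e^t$.

By (21) and Proposition 9, this part therefore tends to zero at each order as $t\to-\infty$. So the connected correlation functions of a BRST-exact insertion with the $O_i$ vanish. ∎

## 7. Proof of Theorem 2

For a permutation $\pi$ of $n$ letters, let $\operatorname{tr}_\pi(X_1,\dots,X_n)$ be the product of normalized traces along the cycles of $\pi$. These forms span the invariant $n$-linear forms on $\mathfrak{su}(N)$. Give such a form the norm
$$\inf\Big\{\sum_\pi|a_\pi|\ :\ F=N^2\sum_\pi a_\pi\operatorname{tr}_\pi\Big\}.$$
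For $n=0$ this is $|F|/N^2$. In every norm above, replace the maximum over colour indices by this norm. We check that all constants can then be chosen independently of $N$.

**Contractions.** For an orthonormal basis $T_a$ and arbitrary matrices $X,Y$,
$$\sum_a\operatorname{tr}(T_aXT_aY)=-\operatorname{tr}X\operatorname{tr}Y+N^{-2}\operatorname{tr}XY,$$
$$\sum_a\operatorname{tr}(T_aX)\operatorname{tr}(T_aY)=-N^{-2}(\operatorname{tr}XY-\operatorname{tr}X\operatorname{tr}Y).$$
Contracting two legs of one form therefore multiplies its norm by at most 2. Joining two forms gives at most twice the product of their norms, since $N^2\cdot N^2\cdot N^{-2}=N^2$. So Lemma 3 holds uniformly in $N$.

Lemmas 4 and 8 hold for kernels with values in any normed space. The norms of $S_{\rm int}$ and $\int J_iO_i$ are bounded uniformly in $N$.

**The maps $h_I$.** On traceless matrices, $\operatorname{tr}_\pi=0$ if $\pi$ has a fixed point. The remaining $\operatorname{tr}_\pi$ are linearly independent when $N\ge n$. Indeed, on the matrix units $X_i=E_{i,\pi'(i)}$ with $\pi'$ fixed-point-free, only $\operatorname{tr}_{\pi'}$ is nonzero.

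The number of legs in $\mathcal M^0_I$ and $\mathcal M^1_I$ is bounded, and $s$ acts by derivatives and commutators that do not involve $N$. Hence, for all but finitely many $N$, the map $s:\mathcal M^0_I\to\mathcal M^1_I$ is one fixed map between fixed normed spaces.

For these $N$ we choose the same $h_I$, using colour inner products in which the basis $N^2\operatorname{tr}_\pi$ is orthonormal. The finitely many other $N$ only affect the constant, so $\sup_N\|h_I\|<\infty$.

**Conclusion.** Sections 5 and 6 now give (2) for $N^{-2}\mathcal G_l$, with constants independent of $N$.

Each $\mathcal G_l$ is built from finitely many contractions and applications of the $h_I$. By the two contraction identities, $N^{-2}\mathcal G_l$ is a polynomial in $N^{-2}$ for large $N$. It therefore converges as $N\to\infty$. The uniform bound and dominated convergence give locally uniform convergence of $N^{-2}\mathfrak B(z)$ in $|z|<1/(eK)$. ∎

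## 8. Dependence on the scheme

Some restriction on the scheme is unavoidable, because a formal redefinition of $\hbar$ can produce any growth rate. The proof allows the natural class of schemes.

In place of (14), one may take $v_{I,l}=-h_Ib_{I,l}+z_{I,l}$ with $sz_{I,l}=0$, where $z_{\emptyset,l}$ is $\mathrm{Spin}(4)$-invariant. The $z_{I,l}$ are the finite renormalizations left free by the master equation. Suppose that $\|z_{I,l}\|\le C_IK_0^l\,l!$. For $l\geq1$,
$$m_{l,n}(0)\ge\alpha^{-2}(n+1)^{-3}\beta^l\,l!.$$
So these terms are absorbed in (16), and in Step 4 of Proposition 10, by enlarging $\beta$. The bound (2) then holds with $K$ depending also on $K_0$ and $C_\emptyset$, but still not on the observables.
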